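\documentclass[11pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Pp}{\mathbb P}
\newcommand{\Ee}{\mathbb E}
\newcommand{\I}{{\bf 1}}
\newcommand{\hT}{\widehat T}
\newcommand{\hS}{\widehat S}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\allowdisplaybreaks

\title{\bfseries Coalescence of geodesics and the highways and byways problem for first-passage percolation in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that geodesics with nearby endpoints coalesce in first-passage percolation on $\Z^d$, for every $d\ge2$. If the endpoints of two long geodesics are within distance $R$, then the geodesics differ in at most $4L$ edges, outside an event of probability $CRL^{-c}$. We deduce solutions, with power-law rates and in every dimension, of the highways and byways problem of Hammersley and Welsh and of the midpoint problem of Benjamini, Kalai and Schramm. Nothing is assumed about the limit shape. The law $\nu$ of the weights may be any absolutely continuous law with an exponential moment. More generally, it may be any useful law with an exponential moment such that
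$$[\nu\wedge(\delta_a\ast\nu)](\R)>0\quad\text{for some }a>0.$$
The proof starts from the splitting of $\nu$ that underlies the refined basic coupling of Luo and Wang.
\end{abstract}

\section{Introduction and Main Results}

We consider first-passage percolation on $\Z^d$ with $d\ge2$. The nearest-neighbour edges carry independent weights $t_e\in[0,\infty)$ with common law $\nu$, and
$$T(\pi)=\sum_{e\in\pi}t_e,\qquad T(x,y)=\inf\{T(\pi):\pi\text{ is a path from $x$ to $y$}\}.$$
A self-avoiding path attaining the infimum is a \emph{geodesic}. An infinite path is a geodesic if all its finite subpaths are. We write $|\cdot|$ for the $\ell^1$-norm. The letters $C,c$ denote positive constants that depend only on $d$ and $\nu$ and may change from line to line.

We make three standing assumptions. \emph{The law $\nu$ overlaps one of its translates:
\begin{equation}\label{overlap}
[\nu\wedge(\delta_a\ast\nu)](\R)>0\quad\text{for some }a>0.
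\end{equation}
It is useful in the sense of van den Berg and Kesten \cite{BK}: with $t_{\min}=\min\operatorname{supp}\nu$,
\begin{equation}\label{useful}
\nu(\{t_{\min}\})<\begin{cases}p_c,&t_{\min}=0;\\ \vec p_c,&t_{\min}>0,\end{cases}
\end{equation}
where $p_c$ and $\vec p_c$ are the critical probabilities of bond percolation and of oriented bond percolation on $\Z^d$. Finally, $\int e^{ct}\,\nu(dt)<\infty$ for some $c>0$.}

Condition \eqref{overlap} holds if $\nu$ has a non-zero absolutely continuous part or at least two atoms. In particular, all three assumptions hold for the exponential, Gamma and uniform laws.

Almost surely, the set of geodesics between two vertices is finite and non-empty (see \eqref{kesten} below). To break ties, let $U_e$ be independent uniform variables on $(0,1)$, independent of the weights. Let $\gamma(x,y)$ be the geodesic from $x$ to $y$ along which $\sum U_e$ is smallest. When $\nu$ has no atoms, this is the only geodesic from $x$ to $y$.

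Three classical questions concern the geometry of these paths; see \cite{ADH} for background.
\begin{itemize}
\item \emph{Coalescence.} Do geodesics from nearby points to a distant target merge within a distance that does not depend on the target?
\item \emph{Highways and byways} (Hammersley and Welsh \cite{HW}). Does the probability that $z$ lies on an infinite geodesic from the origin tend to zero as $|z|\to\infty$?
\item \emph{The midpoint problem} (Benjamini, Kalai and Schramm \cite{BKS}). Does the probability that a geodesic from $-x$ to $x$ visits the origin tend to zero as $|x|\to\infty$?
\end{itemize}

Much is known in the plane. Coalescence of infinite geodesics was studied by Licea and Newman \cite{LN} and by Damron and Hanson \cite{DH14}. The midpoint problem was solved by Damron and Hanson \cite{DH17} under a differentiability assumption on the limit shape, and by Ahlberg and Hoffman \cite{AH} without it. Ahlberg, Hanson and Hoffman \cite{AHH} solved the highways and byways problem. Dembin, Elboim and Peled \cite{DEP1} obtained power-law bounds for coalescence and for the midpoint problem when the limit shape has sufficiently many extreme points. Recent preprints prove that the planar model has no bigeodesics \cite{OA1}, and that its limit shape is strictly convex for exponential weights \cite{OA2}.

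For $d\ge3$ geodesics can pass around one another, and the ordering arguments of the plane are not available. Brito, Damron and Hanson \cite{BDH} showed that geodesic graphs built in a fixed direction contain no doubly infinite paths. Alexander \cite{Al} obtained coalescence estimates under unproved hypotheses on curvature and on the fluctuations of $T$. The closest unconditional result is due to Dembin, Elboim and Peled \cite{DEP2}. For a class of continuous laws, they showed that the number of edges lying on $\gamma(0,x)$ with probability at least $\varepsilon$ is bounded uniformly in $x$. They left open whether these edges are within bounded distance of the endpoints. To our knowledge, none of the three questions has been answered for $d\ge3$. We answer all of them affirmatively.

\subsection{Coalescence of geodesics}

\begin{theorem}\label{th-coal}
There are $C,c>0$ such that the following assertions hold for all $x,x',y,y'\in\Z^d$ and all integers $L\ge1$, where $R=1+|x-x'|+|y-y'|$.
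\begin{itemize}
\item[\rm(a)] If $|x-y|\ge L$, then
$$\Pp\big(\gamma(y',x')\text{ contains none of the first $L$ edges of }\gamma(y,x)\big)\le CRL^{-c}.$$
\item[\rm(b)] If $|x-y|\wedge|x'-y'|\ge2L$, then the symmetric difference of the two edge sets satisfies
$$\Pp\big(\#[\gamma(y,x)\,\triangle\,\gamma(y',x')]>4L\big)\le CRL^{-c}.$$
\end{itemize}
\end{theorem}

The bounds are uniform in the length and the direction of the geodesics. In Section \ref{sec-trees} we use this to show that every weak limit of the tree of geodesics to a distant root is a single tree with one end.

\subsection{Highways, byways and midpoints}

The next result concerns all geodesics, whether or not they are selected by the tie-breaking rule.

\begin{theorem}\label{th-high}
There are $C,c>0$ such that for all $x,z\in\Z^d$ and $1\le r\le|x-z|$,
\begin{equation}\label{high}
\Pp\big(z\text{ lies on a geodesic from $x$ to some $y$ with }|y-z|\ge r\big)\le Cr^{-c}.
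\end{equation}
In particular:
\begin{itemize}
\item[\rm(a)] for $z\ne0$, $\ \Pp(z\text{ lies on an infinite geodesic from }0)\le C|z|^{-c}$;
\item[\rm(b)] for $z\notin\{x,y\}$, $\ \Pp(z\text{ lies on a geodesic from $x$ to $y$})\le C(|z-x|\wedge|z-y|)^{-c}$.
\end{itemize}
\end{theorem}

Part (a) solves the highways and byways problem. Part (b) solves the midpoint problem and the question left open in \cite{DEP2}: an edge used with probability at least $\varepsilon$ is within distance $C\varepsilon^{-1/c}$ of an endpoint.

Three comments are in order. Firstly, the idea that two geodesics cannot avoid each other while their passage times remain nearly equal is taken from \cite{DEP1}, where it is combined with planarity. The passage from coalescence to midpoints by averaging over translations also follows \cite{BKS,DEP1}. Our replacement for planarity is Proposition \ref{p-anti}. It says that $T(y,x)$ is spread over a range of at least $L^c$ \emph{even after conditioning on the geodesic and on all weights outside its first $L$ edges}. A competing geodesic that avoids these edges has a time fixed by the conditioning, so it can rarely match $T(y,x)$.

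Secondly, the proof of that proposition starts from the refined basic coupling, which Luo and Wang \cite{LW} introduced for L\'evy-driven SDEs. They use half of the overlap of a measure with its translate for a step $+a$ and half for a step $-a$, and they couple the remaining mass synchronously. For sums of independent variables this device goes back to Mineka \cite{Mi}. Applied to $\nu$, it extracts fair coins from the weights. Given the geodesic, the coins along it form a uniformly random binary word, subject to upper bounds on its sums over intervals. The problem is thereby one-dimensional for every $d$. The main new step is Theorem \ref{th-words}, a contraction from one scale to the next for a concave function of the number of such words.

Thirdly, our exponents are very small, and in the plane they are far weaker than those of \cite{DEP1} when the latter apply. We do not treat laws that violate \eqref{overlap} or \eqref{useful}. Nor do we exclude bigeodesics for $d\ge3$, since the point $x$ in \eqref{high} is deterministic.

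Section \ref{sec-split} introduces the coins and the regularity properties of geodesics that we need. Section \ref{sec-words} contains the general result on words and makes no reference to the lattice. Theorems \ref{th-coal} and \ref{th-high} are proved in Section \ref{sec-proofs}, and limits of geodesic trees are treated in Section \ref{sec-trees}. Two counting inequalities are proved in the appendix.

\section{Refined basic coupling for the edge weights}\label{sec-split}

\subsection{Splitting the law of a weight}

Fix $a$ as in \eqref{overlap} and put $\mu_{\pm a}=\nu\wedge(\delta_{\pm a}\ast\nu)$. Translation commutes with the minimum of measures, so
\begin{equation}\label{shift}
\mu_a=\delta_a\ast\mu_{-a}.
\end{equation}
Let $(\zeta_e,\chi_e)\in[0,\infty)\times\{0,1\}$ have the law
$$\Pp(\zeta_e\in dt,\chi_e=1)=\mu_{-a}(dt),\qquad
\Pp(\zeta_e\in dt,\chi_e=0)=\Big(\nu-\tfrac12\mu_{-a}-\tfrac12\mu_a\Big)(dt).$$
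Let $\xi_e\in\{0,1\}$ be a fair coin. We take all the variables $(\zeta_e,\chi_e)$, $\xi_e$ and $U_e$ independent. By \eqref{shift}, the weights can be realized as
\begin{equation}\label{rep}
t_e=\zeta_e+a\sigma_e,\qquad \sigma_e=\chi_e\xi_e.
\end{equation}
Turning the coin $\xi_e$ over couples two copies of the weight according to
$$t\longrightarrow\begin{cases}
t+a,&\frac12\mu_{-a}(dt);\\
t-a,&\frac12\mu_a(dt);\\
t,&\big(\nu-\frac12\mu_{-a}-\frac12\mu_a\big)(dt).
\end{cases}$$
These are the three rows of the coupling in \cite[Section 2.1]{LW}, with $\nu$ in the role of the L\'evy measure.

Let $f=d\mu_a/d\nu\in[0,1]$. Given all the $t_e$ and $U_e$, the variables $\sigma_e$ are independent, and $\sigma_e=1$ with probability $f(t_e)/2$. The measure $\mu_a$ is non-zero and is carried by $[a,\infty)$. Hence we can fix $f_0>0$ such that
$$A=\{t\ge a:f(t)\ge f_0\}\quad\text{satisfies}\quad\nu(A)>0.$$

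\subsection{Regularity of geodesics}

We use two known estimates. By Kesten \cite[Proposition 5.8]{Ke}, since $\nu(\{0\})<p_c$, there is $c_1>0$ such that
\begin{equation}\label{kesten}
\Pp(\text{some self-avoiding path from $0$ with at least $\ell$ edges has time less than }c_1\ell)\le Ce^{-c\ell}.
\end{equation}
By Jacquet \cite[Theorem 1.4]{Ja}, applied to a pattern consisting of one edge, our standing assumptions and $\nu(A)>0$ give $c_2>0$ such that
\begin{equation}\label{jacquet}
\Pp(\text{some geodesic from $0$ to $z$ has fewer than $c_2|z|$ edges with weight in }A)\le Ce^{-c|z|}.
\end{equation}

Order $\R^2$ lexicographically and put $\hT(\pi)=\big(T(\pi),\sum_{e\in\pi}U_e\big)$. Every edge has positive $\hT$, and almost surely $\gamma(x,y)$ is the unique minimizer of $\hT$ among paths from $x$ to $y$. Consequently,
\begin{equation}\label{subpath}
\text{the part of $\gamma(x,y)$ between two of its vertices $u$ and $v$ is $\gamma(u,v)$.}
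\end{equation}

\begin{lemma}\label{l-reg}
There is $\kappa\in(0,1)$ such that, for all $y\in\Z^d$ and $\ell\ge1$, the following event $\mathscr R(y,\ell)$ has probability at least $1-Ce^{-c\ell}$:
\begin{itemize}
\item[\rm(i)] every geodesic from $y$ with $\ell$ edges ends at distance at least $\kappa\ell$ from $y$, and contains an edge with weight in $A$;
\item[\rm(ii)] every path $\gamma(y,z)$ with $\ell$ edges contains at least $\kappa\ell$ edges with $\sigma_e=1$, and at least one edge with $\zeta_e\ge a$.
\end{itemize}
\end{lemma}

\begin{proof}
Apply Chernoff's bound along a shortest lattice path. For a small $c_3>0$, with probability at least $1-Ce^{-c\ell}$ we have $T(y,z)<c_1\ell$ whenever $|z-y|\le c_3\ell$. Together with \eqref{kesten}, this shows that geodesics from $y$ with $\ell$ edges end at points $z$ with $c_3\ell<|z-y|\le\ell$. By \eqref{jacquet} and a union bound over $z$, outside an event of probability $Ce^{-c\ell}$ they all contain at least $c_2c_3\ell$ edges with weight in $A$. This proves (i).

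Now condition on all the $t_e$ and $U_e$, which determines the at most $(2\ell+1)^d$ paths in (ii). An edge with weight in $A$ has $\sigma_e=1$ with probability at least $f_0/2$. It has $\sigma_e=0$ with probability at least $1/2$, and in that case $\zeta_e=t_e\ge a$. Chernoff's bound and a union bound give (ii).
\end{proof}

\section{Binary words with interval constraints}\label{sec-words}

\subsection{Preliminary calculations}

For integers $u<v$, the \emph{interval} $(u,v]$ is the set $\{u+1,\dots,v\}$, and its \emph{nodes} are $u,u+1,\dots,v$. A \emph{system} on an interval $W$ is a family $D=(D_I)$ with $D_I\in\Z\cup\{+\infty\}$, indexed by the intervals $I\subset W$. For a word $\sigma\in\{0,1\}^W$, write $\sigma(I)=\sum_{i\in I}\sigma_i$, and write $|\sigma|$ for the number of its ones. The word is \emph{admissible} if $\sigma(I)\le D_I$ for all $I$. Let $n(k)=n_D(k)$ be the number of admissible words with $|\sigma|=k$.

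Throughout this section we fix an integer $\ell\ge1$ and numbers
\begin{equation}\label{param}
\alpha\in(0,1),\qquad 0<\theta\le\Big(\frac{\alpha}{112}\Big)^2,\qquad
\varepsilon=\frac{\alpha\sqrt\theta}{112},\qquad \ell_*=\Big\lceil\frac{14}{\sqrt\theta}\Big\rceil\ell.
\end{equation}
Note that $\theta\le\varepsilon\le112^{-2}$.

We shall count the words that become admissible when the constraints across one node are loosened. For a node $h$ and $I=(u,v]$, set
$$r(h,I)=\begin{cases}\big\lfloor \min(h-u,v-h)/\ell\big\rfloor,&u<h<v;\\0,&\text{otherwise}.\end{cases}$$
Call $\sigma$ \emph{$h$-admissible} if $\sigma(I)\le D_I+r(h,I)$ for all $I$. Call it \emph{sparse} if $\sigma(I)<\alpha|I|$ for some interval $I\subset W$ with $|I|\ge4\ell$. Put $\psi_W(\sigma)=|W|^{1/\theta}$ if $\sigma$ is sparse and $\psi_W(\sigma)=1$ otherwise, and define
$$M(D)=\sum_{h\text{ node of }W}\ \sum_{\sigma\ h\text{-admissible}}\psi_W(\sigma).$$
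Clearly $M(D)\ge n(k)$ for every $k$.

Systems are stable under conditioning. Let $V\subset W$ be an interval. Let $\Omega_V$ be the set of words $\omega$ on $W\setminus V$ that satisfy the constraints of all intervals disjoint from $V$. For $\omega\in\Omega_V$, define a system on $V$ by
$$D^\omega_J=\min\{D_I-\omega(I\setminus V):I\cap V=J\}.$$
The admissible words of $D$ are exactly the pairs $(\omega,\tau)$ with $\omega\in\Omega_V$ and $\tau$ admissible for $D^\omega$.

\begin{lemma}\label{l-cond}
Let $s\ge0$ be an integer. Let $\widetilde D$ be obtained from $D$ by adding $s$ to $D_I$ for some intervals $I$, each of which contains $V$ and extends at least $s\ell$ sites beyond $V$ on both sides. Then
$$\sum_{\omega\in\Omega_V}M(\widetilde D^\omega)\le M(D).$$
In particular, this holds for $\widetilde D=D$.
\end{lemma}

\begin{proof}
Let $h$ be a node of $V$ and let $I$ meet $V$. We always have $r(h,I\cap V)\le r(h,I)$. If $D_I$ has been increased, then $r(h,I\cap V)+s\le r(h,I)$. Hence, if $\tau$ is $h$-admissible for $\widetilde D^\omega$, then $(\omega,\tau)$ is $h$-admissible for $D$. Moreover, $\psi_V(\tau)\le\psi_W(\omega,\tau)$. Summing over $h$, $\omega$ and $\tau$ gives the assertion.
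\end{proof}

Next, divide $W$ into five consecutive intervals $V_1,\dots,V_5$, and put $V^\circ=V_2\cup V_3\cup V_4$. For an integer $s\ge0$, let $D^{[s]}$ be the system obtained by adding $s$ to $D_I$ for every $I$ that meets both $V_1$ and $V_5$. For $\eta\in\{0,1\}^{V^\circ}$ and $p,q\in\Z$, let $Z_s(\eta;p,q)$ be the number of $D^{[s]}$-admissible words with
$$\sigma|_{V^\circ}=\eta,\qquad\sigma(V_1)=p,\qquad\sigma(V_5)=q.$$
The following inequalities are proved in the appendix.

\begin{lemma}\label{l-lattice}
For all $k,\eta,p,q$ and $s\ge0$,
\begin{align}
n(k-1)\,n(k+1)&\le n(k)^2,\label{logconc}\\
Z_0(\eta;p+s,q-s)\,Z_0(\eta;p,q)&\le Z_s(\eta;p+s,q)\,Z_0(\eta;p,q-s).\label{swap}
\end{align}
\end{lemma}

\subsection{General result}

\begin{theorem}\label{th-words}
Let $j\ge0$ be an integer, and let $D$ be a system on an interval $W$ with $|W|\ge5^j\ell_*$. Then for every $k$,
\begin{equation}\label{main}
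n(k)-n(k-1)\le(1-\varepsilon)^j\,M(D)^\theta\,n(k)^{1-\theta}.
\end{equation}
Consequently, if the number $N(D)$ of admissible words is positive, then
\begin{equation}\label{maxatom}
\max_k\frac{n(k)}{N(D)}\le(1-\varepsilon)^j\bigg(\frac{(|W|+1)M(D)}{N(D)}\bigg)^\theta.
\end{equation}
\end{theorem}

The proof is an induction on scales. Suppose that passing from one scale to the next does not improve the bound. Then the bound is nearly attained in both $V_1$ and $V_5$, so that many ones can be moved from one of these intervals to the other at little cost. Loosening the long constraints then creates more words than the induction hypothesis for $V_3$ allows.

\begin{proof}
We have $\max_kn(k)\le\sum_k(n(k)-n(k-1))^+$, so \eqref{maxatom} follows from \eqref{main} and H\"older's inequality. For $j=0$, \eqref{main} holds because $M(D)\ge n(k)$. Assume that it holds for some $j$ and all systems. Suppose that it fails for $j+1$, for a system $D$ with $|W|\ge5^{j+1}\ell_*$ and some $k$. Then $n(k)>0$. Put
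$$\Gamma=\frac{M(D)}{n(k)}\ge1,\qquad\Lambda=(1-\varepsilon)^j\Gamma^\theta,\qquad
\rho=\frac{n(k-1)}{n(k)},\qquad\lambda=1-\rho.$$
The failure of \eqref{main} means that
\begin{equation}\label{fail}
(1-\varepsilon)\Lambda<\lambda\le1.
\end{equation}

If $k<\alpha|W|$, then every word with $k$ ones is sparse. In that case $\Gamma^\theta\ge|W|$ and $(1-\varepsilon)\Lambda\ge1$, contrary to \eqref{fail}. Thus $k\ge\alpha|W|$. Replacing a one by a zero preserves admissibility, so $k\,n(k)\le|W|\,n(k-1)$. Hence
\begin{equation}\label{rho}
\alpha\le\rho<1.
\end{equation}

Divide $W$ into $V_1,\dots,V_5$, each of length at least $5^j\ell_*$, and set $s_*=\lfloor7/(\sqrt\theta\lambda)\rfloor$. By \eqref{fail}, $\lambda>(1-\varepsilon)^{j+1}\ge5^{-j}/2$. Therefore
\begin{equation}\label{sstar}
\frac6{\sqrt\theta}\le\lambda s_*\le\frac7{\sqrt\theta},\qquad s_*\ell\le5^j\ell_*.
\end{equation}

\emph{Step $1$. Moving ones between $V_1$ and $V_5$.} For $\omega\in\Omega_{V_1}$, write $n_\omega=n_{D^\omega}$ and $i=k-|\omega|$. The induction hypothesis and the inequality $x^\theta y^{1-\theta}\le\theta x+y$ give
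$$n_\omega(i)-n_\omega(i-1)\le\Lambda\Big(\frac{M(D^\omega)}\Gamma\Big)^\theta n_\omega(i)^{1-\theta}
\le\Lambda n_\omega(i)+\theta\Lambda\frac{M(D^\omega)}\Gamma.$$
Subtracting $\lambda n_\omega(i)$ and using \eqref{fail}, we obtain
$$\big(\rho\,n_\omega(i)-n_\omega(i-1)\big)^+\le\varepsilon\Lambda n_\omega(i)+\theta\Lambda\frac{M(D^\omega)}\Gamma.$$
By Lemma \ref{l-cond}, and since $\theta\le\varepsilon$ and $\Lambda\le2\lambda$,
\begin{equation}\label{defect}
\sum_\omega\big(\rho\,n_\omega(i)-n_\omega(i-1)\big)^+\le(\varepsilon+\theta)\Lambda\,n(k)\le4\varepsilon\lambda\,n(k).
\end{equation}

Define two probability distributions on the pairs $(\eta,p)$ by
$$P(\eta,p)=\frac{Z_0(\eta;p,k-|\eta|-p)}{n(k)},\qquad
Q(\eta,p)=\frac{Z_0(\eta;p,k-1-|\eta|-p)}{n(k-1)}.$$
Sum $\rho\,n_\omega(i)-n_\omega(i-1)$ over all $\omega$ with $\omega|_{V^\circ}=\eta$ and $i=p$. The result is $n(k-1)[P(\eta,p)-Q(\eta,p-1)]$. Thus \eqref{defect} and \eqref{rho} yield
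$$\sum_{\eta,p}\big(P(\eta,p)-Q(\eta,p-1)\big)^+\le\frac{4\varepsilon\lambda}\alpha.$$
The same argument with $V_5$ in place of $V_1$ yields
$$\sum_{\eta,p}\big(P(\eta,p)-Q(\eta,p)\big)^+\le\frac{4\varepsilon\lambda}\alpha.$$
Both sums are total variation distances. Hence the distance between $P$ and its shift by one unit in $p$ is at most $8\varepsilon\lambda/\alpha=\sqrt\theta\lambda/14$. By the triangle inequality and \eqref{sstar},
\begin{equation}\label{half}
\sum_{\eta,p}P(\eta,p+s)\wedge P(\eta,p)\ge\frac12,\qquad0\le s\le s_*.
\end{equation}

\emph{Step $2$. A lower bound for the loosened systems.} Let $m(s)$ be the number of $D^{[s]}$-admissible words with $k+s$ ones, so that $m(0)=n(k)$. Write $q=k-|\eta|-p$. By \eqref{half}, \eqref{swap} and the Cauchy--Schwarz inequality,
\begin{align*}
\frac{n(k)}2&\le\sum_{\eta,p}\big(Z_0(\eta;p+s,q-s)\,Z_0(\eta;p,q)\big)^{1/2}\\
&\le\sum_{\eta,p}\big(Z_s(\eta;p+s,q)\,Z_0(\eta;p,q-s)\big)^{1/2}\le\big(m(s)\,n(k-s)\big)^{1/2}.
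\end{align*}
The sequence $n$ is positive on $\{0,\dots,k\}$, so \eqref{logconc} gives $n(k-s)\le\rho^sn(k)$. Therefore
\begin{equation}\label{lower}
m(s)\ge\tfrac14\,\rho^{-s}m(0),\qquad0\le s\le s_*.
\end{equation}

\emph{Step $3$. An upper bound for the loosened systems.} Let $1\le s\le s_*$. For $\omega\in\Omega_{V_3}$, now let $n_\omega$ be the counting function of $(D^{[s]})^\omega$, and let $i=k+s-|\omega|$. We sum only over those $\omega$ for which $n_\omega(i)>0$. Then $\sum_\omega n_\omega(i)=m(s)$.

Take such an $\omega$ and a word $\tau$ counted by $n_\omega(i-1)$. Every interval $I$ that meets both $V_1$ and $V_5$ contains $V_3$. Its constraint in $D^{[s]}$ is satisfied when $V_3$ carries $i$ ones, so $(\omega,\tau)$ satisfies it with one unit to spare. Thus $(\omega,\tau)$ is $D^{[s-1]}$-admissible, and $\sum_\omega n_\omega(i-1)\le m(s-1)$.

By \eqref{sstar}, Lemma \ref{l-cond} applies with $V=V_3$ and $\widetilde D=D^{[s]}$. The induction hypothesis and H\"older's inequality then give
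$$m(s)-m(s-1)\le(1-\varepsilon)^j\sum_\omega M\big((D^{[s]})^\omega\big)^\theta n_\omega(i)^{1-\theta}
\le\Lambda\,m(0)^\theta m(s)^{1-\theta}.$$
Insert \eqref{lower}, and use $\rho\le e^{-\lambda}$ and $4^\theta\Lambda\le(1+3\varepsilon)\lambda$. This gives
$$\frac{m(s-1)}{m(s)}\ge1-4^\theta\Lambda\rho^{\theta s}\ge\rho+\lambda\big(1-e^{-\theta\lambda s}\big)-3\varepsilon\lambda.$$
Since $\theta\lambda s\le7\sqrt\theta\le1$, we have $1-e^{-\theta\lambda s}\ge\theta\lambda s/2$. By \eqref{rho},
$$\frac{m(s-1)}{\rho\,m(s)}\ge1+\frac{\theta\lambda^2s}2-\frac{3\varepsilon\lambda}\alpha
\ge\Big(1+\frac{\theta\lambda^2s}2\Big)\Big(1-\frac{3\varepsilon\lambda}\alpha\Big).$$
Multiplying over $s=1,\dots,s_*$ and using \eqref{sstar}, we find that
$$\frac{m(0)}{\rho^{s_*}m(s_*)}\ge\Big(1+\frac{\theta\lambda^2s_*^2}4\Big)\Big(1-\frac{3\varepsilon\lambda s_*}\alpha\Big)\ge10\cdot\frac{13}{16}>4.$$
This contradicts \eqref{lower} and completes the induction.
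\end{proof}

\section{Proofs of the main results}\label{sec-proofs}

\subsection{Fluctuations conditional on the geodesic}

Fix $x,y\in\Z^d$ and an integer $L$ with $1\le L\le|x-y|$. For a self-avoiding path $g$ from $y$ to $x$, let $\mathscr F_g$ be the $\sigma$-field generated by all the variables $(\zeta_e,\chi_e)$, $U_e$ and $\xi_e$, \emph{except} the coins $\xi_e$ on the first $L$ edges of $g$.

\begin{proposition}\label{p-anti}
There are $C,\beta>0$, depending only on $d$ and $\nu$, with the following property. For each self-avoiding path $g$ from $y$ to $x$, let $X_g$ be an $\mathscr F_g$-measurable variable with values in $\R\cup\{\infty\}$. Then, with $\gamma=\gamma(y,x)$,
$$\Pp\big(|T(y,x)-X_\gamma|\le K\big)\le CKL^{-\beta},\qquad K\ge1.$$
\end{proposition}

\begin{proof}
We may assume that $L$ is large. With $\kappa$ from Lemma \ref{l-reg}, we apply Section \ref{sec-words} with
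$$W=(0,L],\qquad\ell=\lceil\sqrt L\rceil,\qquad\alpha=\frac\kappa2,\qquad\sqrt\theta=\frac\alpha{896(d+1)}.$$
Let $\mathscr G$ be the intersection of the events $\mathscr R(z,\ell)$ over $|z-y|\le L$. Then $\Pp(\mathscr G^c)\le Ce^{-c\sqrt L}$.

\emph{Step $1$. The system attached to a path.} Fix $g$, with vertices $g_0,\dots,g_N$ and edges $e_1,\dots,e_N$. Write $g[u,v]$ for its part from $g_u$ to $g_v$, and put $\hS_i=\hT(g[0,i])$. Let $\sigma^g=(\sigma_{e_i})_{i\in W}$. Given $\mathscr F_g$, this word is uniform on the set of words $\tau$ with $\tau_i\le\chi_{e_i}$ for all $i$. Denote the size of that set by $2^{\chi(g)}$.

An \emph{excursion} is a self-avoiding path that joins two distinct vertices of $g$ and contains no edge of $g$. Every self-avoiding path between vertices of $g$ splits into edges of $g$ and excursions. Hence, almost surely, $\gamma=g$ if and only if, for all $u<v$,
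\begin{equation}\label{exc}
\hS_v-\hS_u<\hT(\pi)\quad\text{for every excursion $\pi$ between $g_u$ and $g_v$}.
\end{equation}
The right-hand side is $\mathscr F_g$-measurable, and so is the left-hand side if $u\ge L$. If $u<L$, then by \eqref{rep} the left-hand side is an $\mathscr F_g$-measurable vector plus $(a\sigma^g(I),0)$, where $I=(u,v\wedge L]$.

For $I\subset W$, consider all pairs $u<v$ with $(u,v\wedge L]=I$. Let $D_I$ be the supremum of the integers $k$ such that \eqref{exc} holds for all these pairs when $\sigma^g(I)$ is replaced by $k$. For $I=\{i\}$, we further replace $D_I$ by $D_I\wedge\chi_{e_i}$. This defines an $\mathscr F_g$-measurable system $D=D_g$.

Call $g$ \emph{eligible} if \eqref{exc} holds whenever $u\ge L$, and if any $\ell$ consecutive edges among $e_1,\dots,e_L$ include one with $\zeta_e\ge a$. Eligibility is $\mathscr F_g$-measurable. If $g$ is eligible, then $\gamma=g$ exactly when $\sigma^g$ is admissible. On $\mathscr G$, the path $\gamma$ is eligible.

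\emph{Step $2$. Loosened words give concatenations of two geodesics.} We claim that if $g$ is eligible and $\sigma^g$ is $h$-admissible for a node $h$ of $W$, then
\begin{equation}\label{two}
g[0,h]=\gamma(y,g_h),\qquad g[h,N]=\gamma(g_h,x).
\end{equation}
Let $\pi$ be an excursion between $g_u$ and $g_v$, where $u<v$. If $v\le h$ or $u\ge h$, then the corresponding constraint has not been loosened, and \eqref{exc} holds. If $u<h<v$, put $r=r(h,(u,v\wedge L])$. Then
$$\hT(\pi)>\hS_v-\hS_u-(ar,0).$$
Both $(u,h]$ and $(h,v\wedge L]$ have at least $r\ell$ elements. By eligibility, both $g[u,h]$ and $g[h,v]$ therefore contain at least $r$ edges of weight at least $a$. It follows that
$$\hT(\pi)>\hS_h-\hS_u\quad\text{and}\quad\hT(\pi)>\hS_v-\hS_h.$$

Now consider the function $g_i\mapsto\hS_{i\wedge h}$. Along an edge of $g$, it changes by at most the $\hT$-value of that edge. By the above, along an excursion it changes by strictly less than the $\hT$-value of the excursion. A self-avoiding path from $g_0$ to $g_h$ other than $g[0,h]$ contains an excursion, so its $\hT$-value exceeds $\hS_h$. This proves the first identity in \eqref{two}. The second follows in the same way from the function $g_i\mapsto\hS_{i\vee h}$.

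\emph{Step $3$. The mean of $M/N$ is polynomial in $L$.} By \eqref{two}, a pair $(g,h)$ as in Step 2 is determined by the vertex $g_h$. So in every environment there are at most $(2L+1)^d$ such pairs.

On $\mathscr G$, none of the corresponding words $\sigma^g$ is sparse. Indeed, an interval $I$ with $|I|\ge4\ell$ contains at least $|I|/\ell-2\ge|I|/(2\ell)$ disjoint intervals of length $\ell$, each lying on one side of $h$. By \eqref{two}, \eqref{subpath} and Lemma \ref{l-reg}(ii), each of them carries at least $\kappa\ell$ ones. Hence $\sigma^g(I)\ge\alpha|I|$.

The constraints on single sites are never loosened. Thus every $h$-admissible word is a possible value of $\sigma^g$, of conditional probability $2^{-\chi(g)}$. For eligible $g$ we also have $\Pp(\gamma=g\,|\,\mathscr F_g)=2^{-\chi(g)}N(D_g)$. Therefore
\begin{align}
\Ee\bigg[\frac{M(D_\gamma)}{N(D_\gamma)};\ \gamma\text{ eligible}\bigg]
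&\le\sum_g\Ee\big[2^{-\chi(g)}M(D_g);\ g\text{ eligible}\big]\notag\\
&=\Ee\sum_{g\text{ eligible}}\ \sum_{h=0}^L\psi_W(\sigma^g)\,\I_{\{\sigma^g\text{ is $h$-admissible}\}}\notag\\
&\le(2L+1)^d\big(1+L^{1/\theta}\,\Pp(\mathscr G^c)\big)\le CL^d.\label{poly}
\end{align}

\emph{Step $4$. Conclusion.} On $\{\gamma=g\}$, the time $T(y,x)$ is an $\mathscr F_g$-measurable quantity plus $a|\sigma^g|$. Hence the event $|T(y,x)-X_g|\le K$ leaves at most $2K/a+1$ values for $|\sigma^g|$. Let $j$ be the largest integer with $5^j\ell_*\le L$. Since $\ell_*\le C\sqrt L$, we have $(1-\varepsilon)^j\le CL^{-\varepsilon/4}$. By \eqref{maxatom}, Jensen's inequality and \eqref{poly},
\begin{align*}
\Pp\big(|T(y,x)-X_\gamma|\le K\big)
&\le\Pp(\mathscr G^c)+CKL^{-\varepsilon/4}\,\Ee\bigg[\Big(\frac{(L+1)M(D_\gamma)}{N(D_\gamma)}\Big)^\theta;\ \gamma\text{ eligible}\bigg]\\
&\le\Pp(\mathscr G^c)+CKL^{-\varepsilon/4+(d+1)\theta}.
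\end{align*}
Our choice of $\theta$ gives $\varepsilon/4=2(d+1)\theta$. The assertion follows with $\beta=(d+1)\theta$.
\end{proof}

\begin{remark}
Polynomial volume growth is used in \eqref{poly}, and this is the only place where the dimension affects $\beta$ other than through $\kappa$. For constant $X_g$, the proposition is a small ball estimate for $T(y,x)$; compare the logarithmic planar bounds in \cite{NP,El}. Such an unconditional estimate would not suffice below, because passage times between nearby pairs of points are strongly correlated.
\end{remark}

\subsection{Proof of the coalescence theorem}

\begin{proof}[Proof of Theorem $\ref{th-coal}$]
(a) Let $X_g$ be the infimum of $T(\pi)$ over the paths $\pi$ from $y'$ to $x'$ that contain none of the first $L$ edges of $g$. This variable is $\mathscr F_g$-measurable. On the event in (a) we have $X_\gamma=T(y',x')$, and hence
$$|T(y,x)-X_\gamma|\le T(y,y')+T(x,x').$$
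By the exponential moment assumption, the right-hand side exceeds $K=C(R+\log L)$ with probability at most $2/L$, provided that $C$ is large. Proposition \ref{p-anti} now bounds the probability in (a) by
$$C(R+\log L)L^{-\beta}+2/L\le CRL^{-\beta/2}.$$

(b) Apply (a) to the two paths and to their reversals. Outside an event of probability $CRL^{-c}$, the path $\gamma(y',x')$ contains one of the first $L$ edges and one of the last $L$ edges of $\gamma(y,x)$. By \eqref{subpath}, it then contains the whole part of $\gamma(y,x)$ between these edges. So it misses at most $2L$ edges of $\gamma(y,x)$. Exchanging the roles of the two paths completes the proof.
\end{proof}

\subsection{Proof of the highways theorem}

For $w\ne x$, let $\phi_x(w)$ be the vertex that follows $w$ on $\gamma(w,x)$, and let $\phi_x(x)$ be any fixed neighbour of $x$. By \eqref{subpath}, the paths $\gamma(w,x)$ form a tree rooted at $x$, with parent map $\phi_x$. Let $H_x(L)$ be the set of vertices $z$ such that $z=\phi_x^L(w)$ for some $w$. When $|x-z|>L$, the event $\{z\in H_x(L)\}$ is determined by the values of $\phi_x$ within distance $L$ of $z$. From now on, $c_0\in(0,1)$ denotes an exponent for which Theorem \ref{th-coal} holds.

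\begin{lemma}\label{l-depth}
If $L\ge1$ and $|x|\ge10dL$, then
\begin{equation}\label{depth}
\Pp\big(0\in H_x(2L)\big)\le CL^{-c_0/2}+CL^{d+1}|x|^{-c_0}.
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step $1$. A bound on average.} Let $B=[-L,L]^d\cap\Z^d$, $B'=[-3L,3L]^d\cap\Z^d$ and $R=\lceil L^{c_0/2}\rceil$. Tile $\Z^d$ by cubes with $R^d$ vertices each, and fix a vertex $v_Q$ in each cube $Q$. Call $w\in Q\cap B'$ \emph{good} if
\begin{itemize}
\item[(i)] the paths $\gamma(w,x)$ and $\gamma(v_Q,x)$ merge at a vertex that each of them reaches within $L$ steps;
\item[(ii)] every geodesic from $w$ to a vertex of $Q$ has at most $dR/\kappa$ edges.
\end{itemize}
By Theorem \ref{th-coal}(a) and Lemma \ref{l-reg}(i), a vertex fails to be good with probability at most $CRL^{-c_0}+Ce^{-cR}\le CL^{-c_0/2}$. Let $Y$ be the number of vertices of $B'$ that are not good, and put $H=H_x(2L)\cap B$.

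For each $z\in H$, choose $w$ with $\phi_x^{2L}(w)=z$, and set $w_i(z)=\phi_x^{2L-i}(w)\in B'$ for $L<i\le2L$. Since $\phi_x^i(w_i(z))=z$, the map $z\mapsto w_i(z)$ is injective for each $i$. Hence there are at least $L(\#H-Y)$ pairs $(z,i)$ for which $w_i(z)$ is good.

Take such a pair, and let $Q$ be the cube containing $w_i(z)$. By (i) and $L<i\le2L$, the vertex $z$ is reached within the first $3L$ steps of $\gamma(v_Q,x)$. There are thus at most $CL(L/R)^d$ possibilities for $(Q,z)$. For a given $z$, the vertices $w_i(z)$ are distinct and lie on one geodesic. So, by (ii), each $(Q,z)$ arises from at most $CR$ values of $i$. Consequently,
$$\#H\le Y+CL^dR^{1-d}.$$
Taking expectations and using $d\ge2$, we obtain
\begin{equation}\label{average}
\frac1{\#B}\sum_{z\in B}\Pp\big(z\in H_x(2L)\big)\le CL^{-c_0/2}.
\end{equation}

\emph{Step $2$. Moving the root.} Let $z\in B$ and $|w|\le2L$. The first $\lfloor|x|/2\rfloor$ edges of $\gamma(x,w)$ do not reach $w$. If $\gamma(x-z,w)$ contains one of these edges, then $\phi_x(w)=\phi_{x-z}(w)$ by \eqref{subpath}. Thus Theorem \ref{th-coal}(a) gives
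\begin{equation}\label{root}
\Pp\big(\phi_x(w)\ne\phi_{x-z}(w)\big)\le CL|x|^{-c_0}.
\end{equation}
By a union bound over $w$ and translation invariance,
\begin{align*}
\Pp\big(0\in H_x(2L)\big)&\le\Pp\big(0\in H_{x-z}(2L)\big)+CL^{d+1}|x|^{-c_0}\\
&=\Pp\big(z\in H_x(2L)\big)+CL^{d+1}|x|^{-c_0}.
\end{align*}
Averaging over $z\in B$ and applying \eqref{average} proves \eqref{depth}.
\end{proof}

\begin{proof}[Proof of Theorem $\ref{th-high}$]
We may assume that $r$ is large. Take $L=\lfloor r^{c_0/(d+2)}\rfloor$. If $z\in\gamma(x,y)$ and $|y-z|\ge r$, then $z\in H_x(2L)$. Lemma \ref{l-depth} and translation invariance therefore give, for $r\le|x-z|$,
\begin{equation}\label{selected}
\Pp\big(z\in\gamma(x,y)\text{ for some $y$ with }|y-z|\ge r\big)\le Cr^{-c}.
\end{equation}
This proves \eqref{high} when geodesics are unique.

In general, put $\ell=\lceil\log^2r\rceil$. For an edge $e$ within distance $\ell$ of $z$, let $F_e$ be the event that $e$ lies on a geodesic from $x$ to some $y$ with $|y-z|\ge r$. Let $F_e'$ be the event that $e\in\gamma(x,y)$ for some such $y$. By Lemma \ref{l-reg}(i), outside an event of probability $Ce^{-c\ell}$, the event in \eqref{high} implies $F_e\cap\{t_e\in A\}$ for one of these edges.

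Suppose that $e$ lies on a geodesic from $x$ to $y$, and lower $t_e$ by $a$. Then every geodesic from $x$ to $y$ in the new environment contains $e$. Using $f\ge f_0$ on $A$ and then \eqref{shift}, we get
\begin{align*}
f_0\,\Pp(F_e,\,t_e\in A)&\le\int\Pp(F_e\,|\,t_e=t)\,\mu_a(dt)=\int\Pp(F_e\,|\,t_e=t+a)\,\mu_{-a}(dt)\\
&\le\int\Pp(F_e'\,|\,t_e=t)\,\mu_{-a}(dt)\le\Pp(F_e').
\end{align*}
Applying \eqref{selected} to an endpoint of $e$, with $r/2$ in place of $r$, gives $\Pp(F_e')\le Cr^{-c}$. There are at most $C\ell^d$ edges $e$, so \eqref{high} follows with a smaller exponent.

For (a), take $x=0$ and $r=|z|$ in \eqref{high}. For (b), take $r=|z-x|\wedge|z-y|$.
\end{proof}

\section{A further application: limits of geodesic trees}\label{sec-trees}

Each $\phi_x(w)-w$ takes one of $2d$ values. Hence the laws of the pairs $((t_e),\phi_x)$, $x\in\Z^d$, form a tight family in the product topology. Limits of this kind were used in the plane in \cite{DH14} and in general dimension in \cite{BDH}, with distant hyperplanes as targets and an additional averaging. For point targets, our estimates show that the limits are connected, and no averaging is needed.

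\begin{theorem}
Let $|x_n|\to\infty$, and suppose that $((t_e),\phi_{x_n})$ converges in law to $((t_e),\phi)$. Then the limit law is invariant under translations of $\Z^d$, and almost surely the following assertions hold.
\begin{itemize}
\item[\rm(a)] For every $w$, the path $(\phi^i(w))_{i\ge0}$ is an infinite geodesic.
\item[\rm(b)] Any two of these geodesics coalesce.
\item[\rm(c)] Every vertex lies on only finitely many of them.
\end{itemize}
Thus $\phi$ defines a spanning tree of $\Z^d$ with exactly one end.
\end{theorem}

\begin{proof}
Fix $z$. By \eqref{root}, the maps $\phi_{x_n}$ and $\phi_{x_n-z}$ agree on any given finite set with probability tending to one. This gives translation invariance.

Fix $w$ and $i$. Consider the event that the first $i$ steps from $w$ form a self-avoiding path whose time is at most that of every finite path with the same endpoints. This event is closed, and it has probability one for large $n$. Hence it has probability one in the limit, which proves (a).

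The event that the paths from $w$ and $w'$ have no common vertex within their first $L$ steps depends on finitely many values of $\phi$. By Theorem \ref{th-coal}(a), its limiting probability is at most $C(1+|w-w'|)L^{-c_0}$. Letting $L\to\infty$ proves (b).

Similarly, by \eqref{depth} and translation invariance, a given vertex belongs to the range of $\phi^{2L}$ with probability at most $CL^{-c_0/2}$. So, almost surely, the vertices whose paths pass through it lie within a bounded distance of it. This proves (c).
\end{proof}

\section{Appendix: Two counting inequalities}

We use Daykin's inequality \cite{Da}: for finite sets $\mathcal A,\mathcal B\subset\Z^m$,
\begin{equation}\label{daykin}
\#\mathcal A\cdot\#\mathcal B\le\#(\mathcal A\wedge\mathcal B)\cdot\#(\mathcal A\vee\mathcal B).
\end{equation}
Here $\mathcal A\wedge\mathcal B$ and $\mathcal A\vee\mathcal B$ are the sets of coordinatewise minima and maxima of an element of $\mathcal A$ and an element of $\mathcal B$. A set of integer vectors defined by inequalities of the form $S_v-S_u\le c_{uv}$ is closed under both operations, and under adding a constant to all coordinates. Log-concavity statements such as \eqref{logconc} are known for order-preserving maps and for random surfaces; see \cite{DDP,Sh}.

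\begin{proof}[Proof of Lemma $\ref{l-lattice}$]
Write $W=(b_0,b_5]$ and $V_i=(b_{i-1},b_i]$.

(1) Consider the integer vectors $S$, indexed by the nodes of $W$, such that
$$0\le S_i-S_{i-1}\le1,\qquad S_v-S_u\le D_{(u,v]}.$$
The number of them with $(S_{b_0},S_{b_5})=(z,z')$ is $n(z'-z)$. Let $\mathcal A$ and $\mathcal B$ consist of those with boundary values $(0,k+1)$ and $(1,k)$, respectively. The minima have boundary values $(0,k)$, and the maxima have boundary values $(1,k+1)$. So \eqref{daykin} gives \eqref{logconc}.

(2) We may assume that $\eta$ satisfies the constraints of the intervals inside $V^\circ$, since otherwise both sides of \eqref{swap} vanish. Consider the integer vectors $S$ indexed by the nodes of $V_1$ and of $V_5$, whose increments within each of these two intervals lie in $\{0,1\}$. The increments, together with $\eta$, define a word $\sigma$ on $W$. For $I=(u,v]$, impose
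$$\begin{cases}
S_{v\wedge b_1}-S_u\le D_I-\eta(I\cap V^\circ),&\text{if $I$ meets $V_1$ but not $V_5$};\\
S_v-S_{u\vee b_4}\le D_I-\eta(I\cap V^\circ),&\text{if $I$ meets $V_5$ but not $V_1$};\\
S_v-S_u\le D_I-|\eta|,&\text{if $I$ meets both}.
\end{cases}$$
The first two conditions say that $\sigma(I)\le D_I$. The third says that $\sigma(I)\le D_I+S_{b_1}-S_{b_4}$. Hence, for $z_2\ge z_3$, the number of these vectors with $(S_{b_0},S_{b_1},S_{b_4},S_{b_5})=(z_1,z_2,z_3,z_4)$ is
$$Z_{z_2-z_3}(\eta;z_2-z_1,z_4-z_3).$$

Let $\mathcal A$ and $\mathcal B$ consist of the vectors with boundary values
$$(0,p+s,p+s,p+q)\quad\text{and}\quad(s,p+s,p,p+q),$$
respectively. Then $\#\mathcal A=Z_0(\eta;p+s,q-s)$ and $\#\mathcal B=Z_s(\eta;p,q)\ge Z_0(\eta;p,q)$. The minima have boundary values $(0,p+s,p,p+q)$, so there are at most $Z_s(\eta;p+s,q)$ of them. The maxima have boundary values $(s,p+s,p+s,p+q)$, so there are at most $Z_0(\eta;p,q-s)$ of them. Now \eqref{swap} follows from \eqref{daykin}.
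\end{proof}

\end{document}
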